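\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RN}{\mathbb{R}^N}
\newcommand{\Ls}{(-\Delta)^s}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{On entire solutions to a fractional Hardy--H\'enon heat equation:\\
Nonexistence and blow-up rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
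We study $u_t+\Ls u=|x|^\ell|u|^{p-1}u$ with $0<s\le1$. We prove that there is no
nontrivial nonnegative solution in $\RN\times\R$ when $p$ is below both the Sobolev and the
Hardy--Sobolev exponent. This range is optimal for $\ell\le0$, and the result yields universal
pointwise bounds. For $\ell=0$ and every Sobolev subcritical $p$, we show that blow-up is
always of type I, even for sign-changing solutions in arbitrary open sets. For $s=1$, we prove the
nonexistence of bounded positive entire solutions in the whole Hardy--Sobolev subcritical range.
\end{abstract}

\noindent\textbf{Mathematics Subject Classification 2020}: 35R11, 35K58, 35B53, 35B44, 35B45.

\section{Introduction}

The subject of this paper is the parabolic equation
\begin{equation}\label{eq}
u_t+\Ls u=|x|^\ell|u|^{p-1}u,
\end{equation}
whose steady states solve the fractional Hardy--H\'enon equation. Our standing assumption is
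\begin{equation}\label{ass}
0<s\le1,\qquad N\ge1,\qquad \ell>-\min\{N,2s\},\qquad p>1 .
\end{equation}
The operator $\Ls$ has the symbol $|\xi|^{2s}$. For $s<1$ it is given, with a constant $C_{N,s}>0$, by
\[
\Ls\varphi(x)=C_{N,s}\,\mathrm{P.V.}\!\int_{\RN}\frac{\varphi(x)-\varphi(y)}{|x-y|^{N+2s}}\,dy .
\]
We put $p_S(N,\ell):=(N+2s+2\ell)/(N-2s)$ if $N>2s$, and $p_S(N,\ell):=\infty$ otherwise.

For steady states, nonexistence below $p_S(N,\ell)$ is well understood. Hasegawa, Ikoma and
Kawakami \cite{HIK}, following D\'avila, Dupaigne and Wei \cite{DDW}, proved it for solutions
which are stable outside a compact set, and they also treated supercritical exponents under a
Joseph--Lundgren condition. For positive solutions it is due to Gidas and Spruck \cite{GS} when $s=1$ and $\ell=0$, and
we refer to \cite{BQ,DQ,Y} for the general case. A main use of such Liouville theorems is to
obtain a priori estimates by rescaling. To do this for the evolution \eqref{eq}, one has to exclude all
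\emph{entire} solutions, that is, solutions defined in $\RN\times\R$.

For $s=1$ and $\ell=0$, Bidaut-V\'eron \cite{BV} excluded positive entire solutions when
$p<N(N+2)/(N-1)^2$. Pol\'a\v{c}ik, Quittner and Souplet \cite{PQS2} showed that this property
implies universal blow-up and decay estimates, and Quittner \cite{Q16,Q21} finally reached the
optimal range $p<p_S(N,0)$. In the same range, the type I estimate
$\|u(t)\|_\infty\le C(T-t)^{-1/(p-1)}$ was proved in convex domains by Giga and Kohn \cite{GK} for positive
solutions and by Giga, Matsui and Sasayama \cite{GMS} for sign-changing ones. Smooth nonconvex
domains were treated recently by Miura, Takahashi and Zhanpeisov \cite{MTZ}.
For $s=1$ and $\ell\neq0$, Phan \cite{Ph} excluded bounded positive entire solutions for
$p<p_S(N,\ell)$, provided that they are radial or that $p$ is in the range of \cite{BV}. Even in
combination with \cite{Q21}, this leaves open the nonradial case with $\ell>0$ and
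$p_S(N,0)\le p<p_S(N,\ell)$.

The proofs in \cite{Q21,GK,GMS} depend on the monotonicity formula of Giga and Kohn, and no such formula
is available for general $s<1$. In that case, with $\ell=0$, positive entire solutions are excluded for $p\le1+2s/N$
by the Fujita type theorem of Sugitani \cite{Su}. Deng, Sire, Wei and Wu \cite{DSWW} found a
monotonicity formula for $s=1/2$, and used it to classify blow-up when $N\le4$ and $p$ is below an explicit
exponent smaller than $p_S(N,0)$. We are not aware of a Liouville theorem or a
type I estimate in the full subcritical range for any $s<1$.

Our aim is to prove both for every $s$, and to settle the case left open in \cite{Ph}.
We begin with the notions of solution.

\begin{definition}\label{def1}
Let $\Omega\subset\RN$ be open and let $I$ be an open interval. A function $u\ge0$ on $\RN\times I$
is a \emph{nonnegative solution} of \eqref{eq} in $\Omega\times I$ if $u\in C(\Omega\times I)$,
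$u\in L^1_{\rm loc}(I;L^1(\RN,(1+|x|)^{-N-2s}dx))$ and
\[
\iint u\,\bigl(-\varphi_t+\Ls\varphi\bigr)\,dx\,dt=\iint|x|^\ell u^p\varphi\,dx\,dt
\qquad\text{for all }\varphi\in C_c^\infty(\Omega\times I).
\]
For $s=1$ the integrability condition is dropped.
\end{definition}

Let $H^s_0(\Omega)$ be the closure of $C_c^\infty(\Omega)$ in $H^s(\RN)$, and let $A_\Omega$ be the
self-adjoint operator in $L^2(\Omega)$ given by the form $\|(-\Delta)^{s/2}v\|_{L^2(\RN)}^2$ on
$H^s_0(\Omega)$. The kernel of $S_\Omega(t):=e^{-tA_\Omega}$ lies between $0$ and the
kernel $P_t(x-y)$ of $S_{\RN}(t)$, so $S_\Omega(t)$ acts on $L^\infty(\Omega)$. Functions on
$\Omega$ are extended by zero.

\begin{definition}
Let $\ell=0$ and $u_0\in L^\infty(\Omega)$. A function $u$, bounded in $\Omega\times(0,T')$ for each $T'<T$,
is a \emph{mild solution} of the Dirichlet problem for \eqref{eq} in $\Omega\times(0,T)$ if
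\[
u(t)=S_\Omega(t)u_0+\int_0^tS_\Omega(t-\tau)\bigl(|u|^{p-1}u\bigr)(\tau)\,d\tau\qquad\text{for }0<t<T.
\]
\end{definition}

For $z=(x,t)$ we write $Q_r(z):=B_r(x)\times(t-r^{2s},t+r^{2s})$ and $Q_r:=Q_r(0)$.
Here are our results.

\begin{theorem}\label{T1}
Assume \eqref{ass} and $p<p_S(N,\ell)$. Let $u$ be a nonnegative solution of \eqref{eq} in $\RN\times\R$.
\begin{itemize}
\item[\rm(i)] If $p<p_S(N,0)$, which is automatic when $\ell\le0$ or $N\le2s$, then $u\equiv0$.
\item[\rm(ii)] If $s=1$ and $u$ is bounded, or grows at most polynomially in $(x,t)$, then $u\equiv0$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{T2}
Assume \eqref{ass} and $p<\min\{p_S(N,0),p_S(N,\ell)\}$. There is $C=C(N,s,\ell,p)$ such that every
nonnegative solution of \eqref{eq} in a cylinder $Q_R(z_0)$, $z_0=(x_0,t_0)$, satisfies
\[
u(z_0)^{p-1}\le CR^{-2s}(R+|x_0|)^{-\ell}.
\]
\end{theorem}

\begin{theorem}\label{T3}
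Let $0<s\le1$, $\ell=0$ and $1<p<p_S(N,0)$. Let $\Omega\subset\RN$ be any open set, $T<\infty$, and let $u$ be a
mild solution in $\Omega\times(0,T)$, possibly sign-changing, with $\|u_0\|_\infty\le MT^{-1/(p-1)}$. Then
\[
\|u(t)\|_\infty\le C(T-t)^{-\frac1{p-1}}\qquad\text{for }0<t<T,
\]
where $C$ depends only on $N,s,p$ and $M$.
\end{theorem}

The exponent in Theorem \ref{T1} cannot be increased when $\ell\le0$ or $s=1$, since bounded positive
steady states then exist for all $p>p_S(N,\ell)$ (see \cite[Theorem 1.5]{Y}). For $\ell=0$, Theorem \ref{T2} says
that every nonnegative solution in $\Omega\times(0,T)$, whatever its initial and exterior values, satisfies
\[
u(x,t)\le C\Bigl(t^{-\frac1{p-1}}+(T-t)^{-\frac1{p-1}}+\dist(x,\partial\Omega)^{-\frac{2s}{p-1}}\Bigr).
\]
In particular, all global nonnegative solutions in $\RN$ decay at least like $t^{-1/(p-1)}$.
Theorem \ref{T1} does not cover the case $s<1$, $\ell>0$, $p_S(N,0)\le p<p_S(N,\ell)$, which we leave open
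(see Remark \ref{R4}).

None of the proofs uses a monotonicity formula. For Theorem \ref{T1}(i) we start from an
observation used by Quittner \cite{Q16,Q21}: since there are no steady states, a large value of $u$ forces
dissipation of energy nearby. We turn it into a bound for $u$ in weak $L^{2p}$ in terms of $\iint u_t^2$.
Because $2p>p+1$, a crude local energy inequality then closes the estimate.
Theorem \ref{T2} follows by the method of \cite{PQS1,PQS2}, with a treatment of the weight as in \cite{Ph}
and an additional estimate for the nonlocal tails. For Theorem \ref{T3} we show that an upper bound
for a localized energy is inherited by a smaller scale. In Theorem \ref{T1}(ii) the equation is
supercritical away from the origin, and the energy may concentrate. We show that
positivity gives a sign to the stress tensor of the concentrated energy. The idea of combining a
localized virial identity with a comparison of intervals in level sets is taken from the recent
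solution of the elliptic H\'enon--Lane--Emden conjecture \cite{OA} (see also \cite{Le}), and
the inequality we use is a form of continuous Steiner symmetrization \cite{Br}.

Section \ref{S2} collects linear estimates, compactness and energy estimates. Section \ref{S3} treats
$p<p_S(N,0)$ and contains the proofs of Theorems \ref{T1}(i), \ref{T2} and \ref{T3}.
Theorem \ref{T1}(ii) is proved in Section \ref{S4}.

\section{Preliminaries}\label{S2}

In Subsection \ref{S21} we localize the equation by a weight. Subsection \ref{S22} provides the
tools for rescaling arguments, and Subsection \ref{S23} the energy estimates.

The letters $c,C$ stand for positive constants which may change at each occurrence. We write
$\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and the inner product of $L^2(\RN)$, and
$[v]:=\|(-\Delta)^{s/2}v\|$. Set
\[
\beta:=\frac{2s+\ell}{p-1},\qquad\delta:=2\beta+2s-N,\qquad\vartheta:=\frac{p+1}{2p}<1 .
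\]
Then $\delta>0$ if and only if $p<p_S(N,\ell)$. For $z=(x,t)$ and $r>0$ let
$u^{z,r}(y,\tau):=r^\beta u(x+ry,t+r^{2s}\tau)$. If $u$ solves \eqref{eq}, then $u^{z,r}$ solves the same equation
with the coefficient $|y+x/r|^\ell$, and
\begin{equation}\label{scal}
\iint_{Q_R}|\partial_\tau u^{z,r}|^2=r^\delta\iint_{Q_{Rr}(z)}u_t^2 .
\end{equation}
The set $Q_r(z)$ is the ball of radius $r^s$ for the metric $\max\{|x-x'|^s,|t-t'|^{1/2}\}$.

\subsection{Localization of mild solutions}\label{S21}

As in \cite{DDW,HIK}, we use a weight with polynomial decay instead of a cut-off function. Let
\[
\psi(x):=(1+|x|^2)^{-m/2},\qquad m:=\frac N2+s .
\]
Then $\psi\in L^2(\RN)$, and the classical heat kernel bound \cite{BG} reads
\begin{equation}\label{hk}
P_t(x)\le Ct^{-\frac N{2s}}\,\psi\bigl(t^{-\frac1{2s}}x\bigr)^2 .
\end{equation}

\begin{lemma}\label{Lcom}
There is a bounded linear operator $\cB:H^s(\RN)\to L^2(\RN)$ such that
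$\Ls(\psi w)=\psi\Ls w+\cB(\psi w)$ for all $w\in H^s(\RN)$.
\end{lemma}

\begin{proof}
By density it suffices to estimate $\cB v:=\Ls v-\psi\Ls(v/\psi)$ for $v\in C_c^\infty(\RN)$. For $s=1$ this is a
first order operator with bounded coefficients. For $s<1$,
\[
\cB v(x)=C_{N,s}\,\mathrm{P.V.}\!\int_{\RN}\Bigl(\frac{\psi(x)}{\psi(y)}-1\Bigr)\frac{v(y)}{|x-y|^{2m}}\,dy .
\]
On $\{|x-y|<1\}$ the first and second derivatives of $y\mapsto\psi(x)/\psi(y)$ are uniformly bounded.
Writing $v(y)=v(x)+(v(y)-v(x))$, we bound this part of the integral by
\[
C|v(x)|+C\Bigl(\int_{\RN}\frac{|v(x)-v(y)|^2}{|x-y|^{2m}}\,dy\Bigr)^{1/2}.
\]
Since $\psi(x)/\psi(y)\le C+C\psi(x)|x-y|^m$, the remaining part is at most
\[
C\int_{|x-y|\ge1}\frac{|v(y)|}{|x-y|^{2m}}\,dy+C\psi(x)\|v\| .
\]
All these functions have $L^2$ norm at most $C\|v\|_{H^s}$.
\end{proof}

\begin{lemma}\label{Llin}
Let $\Omega$ be open, $T<\infty$, $u_0\in L^\infty(\Omega)$ and $f\in L^\infty(\Omega\times(0,T))$. Put
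$u(t):=S_\Omega(t)u_0+\int_0^tS_\Omega(t-\tau)f(\tau)\,d\tau$ and $v:=\psi u$. Then
\begin{equation}\label{lin0}
\int_0^T\|v\|_{H^s}^2\,dt\le C(N,s,T)\bigl(\|u_0\|_\infty^2+\|f\|_\infty^2\bigr).
\end{equation}
Moreover $v\in H^1_{\rm loc}((0,T);L^2)$, the function $[v]^2$ is locally absolutely continuous in $(0,T)$, and for a.e.\ $t$,
\begin{align}
(v_t,v)+[v]^2&=(\psi f+\cB v,v),\label{lin1}\\
\|v_t\|^2+\frac12\frac d{dt}[v]^2&=(\psi f+\cB v,v_t).\label{lin2}
\end{align}
\end{lemma}

\begin{proof}
If $u_0$ and $f$ have bounded support, then $u$ is the variational solution in
$L^2(0,T;H^s_0(\Omega))\cap C([0,T];L^2)$. By Lemma \ref{Lcom}, $v$ is a variational solution of
\begin{equation}\label{veq}
v_t+A_\Omega v=\psi f+\cB v\qquad\text{in }\Omega\times(0,T).
\end{equation}
Testing with $v$ and using Gronwall's inequality, we get
\[
\sup_{t}\|v\|^2+\int_0^T\|v\|_{H^s}^2\,dt\le C(N,s,T)\Bigl(\|\psi u_0\|^2+\int_0^T\|\psi f\|^2\,dt\Bigr).
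\]
For general data we multiply $u_0$ and $f$ by the indicator function of $B_n$. The corresponding $v_n$ form a
Cauchy sequence by the last estimate, and they converge to $v$ pointwise. This gives \eqref{lin0}
and \eqref{veq}. The right-hand side of \eqref{veq} belongs to $L^2(0,T;L^2)$, so the remaining assertions follow
from the $L^2$ regularity theory for self-adjoint operators \cite[Chapter III]{Bre}.
\end{proof}

\subsection{Local regularity and compactness}\label{S22}

By \eqref{ass} we may fix $q>\max\{1,N/(2s)\}$ with $|x|^\ell\in L^q_{\rm loc}(\RN)$. We recall two known results.

\begin{proposition}\label{Preg}
There are $\alpha\in(0,1)$ and $C$ such that, if $w\in L^\infty(\RN\times(-4,4))$ solves $w_t+\Ls w=f$ in
$B_2\times(-4,4)$ in the sense of distributions, then
\[
\|w\|_{C^\alpha(Q_1)}\le C\Bigl(\|w\|_\infty+\sup_t\|f(t)\|_{L^q(B_2)}\Bigr).
\]
\end{proposition}

For $f=0$ this is classical if $s=1$, and is the interior estimate of \cite{FR}, applied to mollifications of $w$, if $s<1$.
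In general one subtracts the Duhamel integral of $f$ restricted to $B_2\times(-4,4)$. That integral is bounded and H\"older
continuous, because the $L^{q'}$ norms of $P_t$, $t^{1/(2s)}\nabla P_t$ and $t\partial_tP_t$ are multiples of $t^{-N/(2sq)}$.

\begin{proposition}\label{Pell}
If $p<p_S(N,\ell)$, every bounded continuous distributional solution $U\ge0$ of $\Ls U=|x|^\ell U^p$ in $\RN$ vanishes.
\end{proposition}

For $N>2s$ this is contained in \cite[Theorem 1.4]{Y}; see also \cite{GS,BQ,DQ}. For $N\le2s$ it follows from the
classical fact that bounded $s$-superharmonic functions in $\RN$ are constant.

Next we state the doubling lemma of \cite{PQS1} in the form we need.

\begin{lemma}\label{Ldoub}
Let $b,\kappa,r>0$, let $u\ge0$ be bounded in $Q:=Q_{2^{1/s}\kappa r}(z)$, and let $u(z)\ge r^{-b}$. Then there are
$z'$ and $\rho\in(0,r]$ such that $u(z')=\rho^{-b}$, $Q_{\kappa\rho}(z')\subset Q$ and
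$u\le2^{b/s}\rho^{-b}$ in $Q_{\kappa\rho}(z')$.
\end{lemma}

\begin{proof}
Let $z_0:=z$ and $\rho_j:=u(z_j)^{-1/b}$. If the last inequality fails for $(z_j,\rho_j)$, choose
$z_{j+1}\in Q_{\kappa\rho_j}(z_j)$ with $\rho_{j+1}^s<\rho_j^s/2$. Since $\sum_j(\kappa\rho_j)^s\le2(\kappa r)^s$, all
these cylinders lie in $Q$. The process stops because $u$ is bounded in $Q$.
\end{proof}

In the following lemma no bound is assumed outside $Q_{R_k}$.

\begin{lemma}\label{Lcpt}
Let $R_k\to\infty$ and let $u_k$ be nonnegative solutions of $\partial_tu_k+\Ls u_k=a_k(x)u_k^p$ in $Q_{R_k}$, in the sense of
Definition \ref{def1}, with $u_k\le C$ in $Q_{R_k}$. Suppose that either $\sup_{B_{R_k}}|a_k-1|\to0$, or
$a_k=|x-y_k|^\ell$ with $(y_k)$ convergent. Then a subsequence converges locally uniformly to a bounded nonnegative
entire solution of the equation with the coefficient $\lim a_k$.
\end{lemma}

\begin{proof}
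For $s=1$ this follows directly from Proposition \ref{Preg}. Let $s<1$ and write $R=R_k$,
$J:=\{|t|<R^{2s}/2\}$ and $\ell_0:=\min\{\ell,0\}$. We claim that
\begin{equation}\label{tail}
\mathcal T_k:=\int_J\int_{|y|\ge R}\frac{u_k(y,t)}{|y|^{N+2s}}\,dy\,dt\le CR^{-\frac{2s+\ell_0}{p-1}}\to0 .
\end{equation}
Take $x'$ with $|x'|=R/4$. For large $k$ we have $a_k\ge cR^{\ell_0}$ in $B_{R/8}(x')$. Let $\zeta$ be a standard cut-off
function, supported in $B_{R/8}(x')\times\{|t|<R^{2s}\}$ and equal to $1$ in $B_{R/16}(x')\times J$. Fix an integer
$n\ge p/(p-1)$. By convexity $\Ls\zeta^n\le n\zeta^{n-1}\Ls\zeta\le CR^{-2s}\zeta^{n-1}$ everywhere, while
$\Ls\zeta^n(y,t)\le-cR^N|y|^{-N-2s}$ for $|y|\ge R$ and $t\in J$. We test the equation with $\zeta^n$. By $u_k\ge0$ and Young's inequality,
\[
\iint a_ku_k^p\zeta^n+cR^N\mathcal T_k\le CR^{-2s}\iint u_k\zeta^{n-1}
\le\iint a_ku_k^p\zeta^n+CR^{N-\frac{2s+\ell_0}{p-1}},
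\]
which is \eqref{tail}.

The functions $w_k:=u_k\mathbf 1_{B_R}$ are uniformly bounded in $\RN\times J$. In $B_{R/2}\times J$ they satisfy
\[
\partial_tw_k+\Ls w_k=a_kw_k^p+g_k,\qquad g_k(x,t):=C_{N,s}\int_{|y|\ge R}\frac{u_k(y,t)}{|x-y|^{N+2s}}\,dy .
\]
The Duhamel integral $h_k$ of $g_k\mathbf 1_{B_{R/2}\times J}$ obeys $\|h_k\|_\infty\le C\mathcal T_k\to0$. By Proposition
\ref{Preg}, a subsequence of $w_k-h_k$, and hence of $w_k$, converges locally uniformly. We pass to the limit in the
equation for $w_k-h_k$ by dominated convergence and the convergence of $a_k$ in $L^q_{\rm loc}$.
\end{proof}

\subsection{Energy estimates}\label{S23}

\begin{lemma}\label{Lcac}
Let $u$ be a bounded nonnegative entire solution of \eqref{eq} such that $|x|^\ell u^{p-1}$ is bounded in $\{|x|\ge1\}\times\R$.
Then $u_t\in L^\infty(\R^{N+1})$ and, with $C=C(N,s)$,
\[
\iint_{Q_1}u_t^2\le C\int_{-3}^3\int_{\RN}\psi^2\bigl(|x|^\ell u^{p+1}+u^2\bigr)\,dx\,dt .
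\]
\end{lemma}

\begin{proof}
For $0<h<1$ let $w:=u(\cdot,\cdot+h)-u$ and $\omega(h):=\|w\|_\infty$. We have $|w_t+\Ls w|\le C(1+|x|^{\min\{\ell,0\}})\omega(h)$, so
Proposition \ref{Preg} gives $|w(x,t+h)-w(x,t)|\le Ch^\alpha\omega(h)$. Since
$w(x,t+h)+w(x,t)=u(x,t+2h)-u(x,t)$, it follows that $(2-Ch^\alpha)\omega(h)\le\omega(2h)$. By iteration
$\omega(h)\le Ch$, so $u_t$ is bounded.

Let $u^\e$ and $f^\e$ be mollifications in $x$ of $u$ and of $f:=|x|^\ell u^p$. Then $f^\e$ is bounded and $u^\e$ satisfies
Duhamel's formula, so Lemma \ref{Llin} applies to $v=\psi u^\e$ with $\Omega=\RN$. Multiplying \eqref{lin1} by a
cut-off function in time and using Lemma \ref{Lcom}, we get
\[
\int_{-2}^2\|v\|_{H^s}^2\,dt\le C\int_{-3}^3\int_{\RN}\psi^2\bigl(f^\e u^\e+(u^\e)^2\bigr)\,dx\,dt .
\]
If $\eta\in C_c^\infty(-2,2)$ is nonnegative and equal to $1$ on $[-1,1]$, then \eqref{lin2} gives
\[
\frac12\int\eta\|v_t\|^2\,dt\le\iint\eta\psi^2f^\e u^\e_t+C\int_{-2}^2\|v\|_{H^s}^2\,dt .
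\]
As $\e\to0$, we have $\psi^2f^\e\to\psi^2f$ in $L^1(\RN\times(-3,3))$, and $u^\e\to u$, $u_t^\e\to u_t$ boundedly a.e. Since
$\iint\eta\psi^2fu_t=-\frac1{p+1}\iint\eta'\psi^2|x|^\ell u^{p+1}$, the lemma follows.
\end{proof}

Now let $\ell=0$, let $u$ be a mild solution in $\Omega\times(0,T)$, and let $v:=\psi u$. We define
\begin{equation}\label{EGD}
E:=\frac12[v]^2-\frac1{p+1}\int\psi^2|u|^{p+1}dx,\qquad G:=[v]^2+\int\psi^2|u|^{p+1}dx,\qquad D:=\|v_t\|^2 .
\end{equation}
By H\"older's inequality,
\begin{equation}\label{hol}
\|v\|^{p+1}\le C\int\psi^2|u|^{p+1}dx\le CG .
\end{equation}

\begin{lemma}\label{Len}
With constants depending only on $N,s,p$, we have for a.e.\ $t\in(0,T)$
\begin{align}
cG&\le E+C(D^\vartheta+1),\label{ea}\\
E'&\le-\tfrac14D+C(E_++1).\label{eb}
\end{align}
If $0<h\le1$, $h<t\le T-h$, $K\ge1$ and $E\le K$ on $[t-h,t]$, then
\begin{equation}\label{ec}
\int_{t-h}^tD\,d\tau\le C(N,s,p,h)\,K .
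\end{equation}
\end{lemma}

\begin{proof}
By \eqref{lin1},
\[
\frac{p+3}2E+(v_t,v)-(\cB v,v)=\frac{p-1}4[v]^2+\frac{p-1}{2(p+1)}\int\psi^2|u|^{p+1}dx .
\]
By Lemma \ref{Lcom}, \eqref{hol} and Young's inequality,
$|(v_t,v)|+|(\cB v,v)|\le\e G+C_\e(D^\vartheta+1)$ for any $\e>0$. This proves \eqref{ea}. By \eqref{lin2},
$E'=-D+(\cB v,v_t)\le-\frac12D+C(G+1)$. Together with \eqref{ea} and $\vartheta<1$, this gives \eqref{eb}.

We bound $E$ from below by a variant of Levine's argument \cite{Lev}. Whenever $y:=-E$ exceeds a large constant,
\eqref{ea} gives $D\ge cy^{1/\vartheta}$, and then \eqref{eb} gives $y'\ge cy^{1/\vartheta}$. Since $1/\vartheta>1$ and $y$ is finite on
$[t,t+h)$, we must have $y(t)\le C(N,s,p,h)$. Integrating \eqref{eb} over $(t-h,t)$, we obtain \eqref{ec}.
\end{proof}

\section{The Sobolev subcritical case}\label{S3}

In this section $p<\min\{p_S(N,0),p_S(N,\ell)\}$. In particular $\delta>0$.

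\subsection{Nonnegative solutions}

We first treat bounded solutions with $\ell=0$.

\begin{lemma}\label{Ldis}
Let $\ell=0$. There is $L=L(N,s,p)\ge1$ such that, for every bounded nonnegative entire solution $u$, every $z$ and every $r>0$,
\[
u(z)\ge r^{-\beta}\quad\Longrightarrow\quad r^\delta\iint_{Q_{Lr}(z)}u_t^2\ge\frac1L .
\]
\end{lemma}

\begin{proof}
Otherwise, by \eqref{scal}, there are solutions $u_k$ with $u_k(0)\ge1$ and $\iint_{Q_k}|\partial_tu_k|^2<1/k$.
Lemma \ref{Ldoub} with $b=\beta$, $r=1$ and $\kappa=R_k:=2^{-1/s}k$ gives points $z_k$ and radii $\rho_k\le1$. The functions
$U_k:=u_k^{z_k,\rho_k}$ satisfy $U_k(0)=1$ and $U_k\le2^{\beta/s}$ in $Q_{R_k}$. Since $\delta>0$, \eqref{scal} gives
\[
\iint_{Q_{R_k}}|\partial_tU_k|^2\le\rho_k^\delta/k\to0 .
\]
By Lemma \ref{Lcpt}, a subsequence converges to a bounded nonnegative steady state $U$ with $U(0)=1$. This contradicts
Proposition \ref{Pell}.
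\end{proof}

\begin{proposition}\label{P0}
Let $\ell=0$. Every bounded nonnegative entire solution of \eqref{eq} vanishes.
\end{proposition}

\begin{proof}
Put $\Phi:=\sup_z\iint_{Q_1(z)}u_t^2$, which is finite by Lemma \ref{Lcac}. We show that $\Phi\le C(N,s,p)$.

Fix $z$ and $\lambda\ge L^\beta$, and write $\lambda=r^{-\beta}$, so that $Lr\le1$. Consider a maximal family of disjoint cylinders
$Q_{Lr}(z_i)$ with centers in $\{u>\lambda\}\cap Q_1(z)$. They lie in $Q_{2^{1/s}}(z)$, which is covered by a fixed number of unit
cylinders. By Lemma \ref{Ldis} the family has at most $Cr^\delta\Phi$ members. By maximality the cylinders
$Q_{2^{1/s}Lr}(z_i)$ cover $\{u>\lambda\}\cap Q_1(z)$. Since $\delta+N+2s=2p\beta$, we obtain
\[
\bigl|\{u>\lambda\}\cap Q_1(z)\bigr|\le C\Phi\,r^{\delta+N+2s}=C\Phi\,\lambda^{-2p}\qquad\text{for }\lambda\ge L^\beta .
\]
With $\lambda_0:=L^\beta(1+\Phi)^{1/(2p)}$ it follows that
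\[
\iint_{Q_1(z)}u^{p+1}\le C\lambda_0^{p+1}+C\Phi\int_{\lambda_0}^\infty\lambda^{-p}\,d\lambda\le C(1+\Phi)^\vartheta .
\]
We apply Lemma \ref{Lcac} to the translates of $u$. Using $u^2\le1+u^{p+1}$ and $\sum_{j\in\mathbb Z^N}\psi(j)^2<\infty$, we get
\[
\Phi\le C\Bigl(1+\sup_z\iint_{Q_1(z)}u^{p+1}\Bigr)\le C(1+\Phi)^\vartheta .
\]
Since $\vartheta<1$, we conclude that $\Phi\le C(N,s,p)$.

The same bound holds for $u^{0,R}$, so $\iint_{Q_R}u_t^2\le CR^{-\delta}$ for all $R>0$ by \eqref{scal}. Hence $u_t\equiv0$, and
$u\equiv0$ by Proposition \ref{Pell}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
There are three steps.

\medskip\noindent\textbf{Step 1:} \textsl{If $R\le|x_0|/2$, then $|x_0|^\ell u(z_0)^{p-1}\le CR^{-2s}$.}

\smallskip
The function $U(y,\tau):=(|x_0|^\ell R^{2s})^{1/(p-1)}u(x_0+Ry,t_0+R^{2s}\tau)$ solves the equation in $Q_1$ with the coefficient
$a(y)=|x_0+Ry|^\ell/|x_0|^\ell$, and $|a(y)-1|\le C|y|$ in $B_1$. We must bound $U(0)$. Let $b:=2s/(p-1)$, and suppose that
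$U_k(0)=r_k^{-b}$ with $r_k\to0$ for a sequence of such functions. Lemma \ref{Ldoub} with $\kappa=R_k:=r_k^{-1/2}$ gives cylinders
$Q_{R_k\rho_k}(y_k,\tau_k)$ which shrink to the origin. The functions $\rho_k^bU_k(y_k+\rho_ky,\tau_k+\rho_k^{2s}\tau)$ equal $1$ at the
origin and satisfy the first alternative of Lemma \ref{Lcpt}. Their limit contradicts Proposition \ref{P0}.

\medskip\noindent\textbf{Step 2:} \textsl{Every bounded nonnegative entire solution of \eqref{eq} vanishes.}

\smallskip
By Step 1, $u\le C(1+|x|)^{-\beta}$. Since $\ell-(p+1)\beta=-N-\delta$, the functions $|x|^\ell u(\cdot,t)^{p+1}$ have a common integrable
majorant. Thus $\Pi(t):=\int|x|^\ell u^{p+1}dx$ is bounded. Choose $\sigma$ with $(N-2s)_+<\sigma<\min\{2\beta,N\}$. Then
$\int\psi(x/R)^2u^2\,dx\le CR^{N-\sigma}$, and Lemma \ref{Lcac} applied to $u^{0,R}$ gives
\begin{equation}\label{st2}
\iint_{Q_R}u_t^2\le CR^{-2s}\int_{|t|<3R^{2s}}\Pi(t)\,dt+CR^{N-2s-\sigma}.
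\end{equation}
Hence $u_t\in L^2(\R^{N+1})$. If $|t_k|\to\infty$, then by Lemma \ref{Lcpt} a subsequence of $u(\cdot,\cdot+t_k)$ converges to a
steady state, which is zero by Proposition \ref{Pell}. By dominated convergence $\Pi(t)\to0$ as $|t|\to\infty$. Letting $R\to\infty$ in
\eqref{st2}, we get $u_t\equiv0$, and so $u\equiv0$.

\medskip\noindent\textbf{Step 3:} \textsl{Conclusion.}

\smallskip
If $R\le|x_0|$, we apply Step 1 with $R/2$. If $R>|x_0|$, we may assume $R=1$ by scaling, and we must bound $u(z_0)$. Suppose that
$u_k$ are solutions in $Q_1(z_k)$, where $z_k=(x_k,t_k)$ and $|x_k|\le1$, and that $u_k(z_k)=r_k^{-\beta}$ with $r_k\to0$. Lemma \ref{Ldoub} with $b=\beta$ and
$\kappa=r_k^{-1/2}$ gives $z_k'=(x_k',t_k')$ and $\rho_k$, with $z_k'-z_k\to0$. If $x_k'\ne0$ and $k$ is large, Step 1 applies in
$Q_{|x_k'|/2}(z_k')$ and yields $\rho_k^{-\beta}\le C|x_k'|^{-\beta}$. So $x_k'/\rho_k$ is bounded, and a subsequence of $u_k^{z_k',\rho_k}$
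satisfies the second alternative of Lemma \ref{Lcpt}. After a translation, the limit is a nontrivial bounded nonnegative entire solution of
\eqref{eq}. This contradicts Step 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}{\rm(i)}]
Let $R\to\infty$ in Theorem \ref{T2} and use $2s+\ell>0$.
\end{proof}

\subsection{Sign-changing solutions}

Let $\ell=0$ and let $u$ be a mild solution in $\Omega\times(0,T)$. For $x_0\in\RN$ and $r>0$ put $\psi_r(x):=\psi((x-x_0)/r)$ and
\[
E_r(t):=r^\delta\Bigl(\frac12[\psi_ru(t)]^2-\frac1{p+1}\int\psi_r^2|u(t)|^{p+1}dx\Bigr).
\]
This is the energy $E$ of the mild solution $u^{(x_0,0),r}$ at the time $r^{-2s}t$. The constants in Lemma \ref{Len} do not depend on the
open set, so that lemma applies at every scale. All estimates below are uniform in $x_0$. Note that $\psi_r$ is nondecreasing in $r$.
The next lemma takes the place of the monotonicity formula.

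\begin{lemma}\label{Lit}
There are $\theta\in(0,1/2)$ and $K_0\ge1$, depending only on $N,s,p$, with the following property. If $K\ge K_0$, $\tau>0$ and
$E_r\le K$ on $[\tau,T)$, then $E_{\theta r}\le K$ on $[\tau+2(\theta r)^{2s},T)$.
\end{lemma}

\begin{proof}
We may assume $r=1$ and $x_0=0$, and use the notation \eqref{EGD}. Constants depending on $\theta$ are written $C_\theta$.
Let $h:=\theta^{2s}$ and $\tau+2h\le t<T$. By \eqref{ec} on $[t-2h,t-h]$, there is a time $t'$ in this interval at which
\eqref{ea} holds and $D(t')\le C_\theta K$. Hence
\[
G(t')\le CK+C_\theta K^\vartheta .
\]
The function $\psi_\theta/\psi$ is Lipschitz with values in $(0,1]$. Therefore $[\psi_\theta u]\le[v]+C_\theta\|v\|$, and by \eqref{hol},
\[
E_\theta(t')\le\theta^\delta G(t')+C_\theta G(t')^{\frac2{p+1}}\le C\theta^\delta K+C_\theta K^{\vartheta'},
\qquad\vartheta':=\max\Bigl\{\vartheta,\frac2{p+1}\Bigr\}<1 .
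\]
At the scale $\theta$, the interval $[t',t]$ has length at most $2$. So \eqref{eb} and Gronwall's inequality give
\[
E_\theta(t)\le C\bigl(E_\theta(t')_++1\bigr)\le C_1\theta^\delta K+C_\theta K^{\vartheta'},
\]
with $C_1$ independent of $\theta$. Since $\delta>0$, we can fix $\theta$ with $C_1\theta^\delta\le1/2$. We then choose $K_0$ with
$C_\theta K_0^{\vartheta'-1}\le1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
By scaling let $T=1$, and assume $M\ge1$. Constants may now depend on $M$. Since
$\|u(t)\|_\infty\le M+\int_0^t\|u\|_\infty^p\,d\tau$, there is $t_*=t_*(p,M)\in(0,1/4)$ with $|u|\le2M$ for $t\le3t_*$. Put
$r_j:=\theta^jr_0$, where $r_0$ is defined by $2\sum_{j\ge0}r_j^{2s}=t_*$.

By \eqref{lin0} at the scale $r_0$, we have $E_{r_0}\le C$ at some time in $(0,t_*)$. By \eqref{eb}, $E_{r_0}\le K$ on $[t_*,1)$ for some
$K=K(N,s,p,M)\ge K_0$. Lemma \ref{Lit} now gives $E_{r_j}\le K$ on $[2t_*,1)$ for all $j$. By \eqref{ec} with $h=1$ and by \eqref{ea}, both at the scale $r$,
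\begin{equation}\label{GKest}
\int_{t_1-r^{2s}}^{t_1}\int\psi_r^2\Bigl(r^\delta u_t^2+r^{\delta-2s}|u|^{p+1}\Bigr)dx\,dt\le C
\quad\text{if } r\in\{r_j\},\quad \tfrac52t_*\le t_1\le1-r^{2s}.
\end{equation}

Fix $t\in(0,1)$ and write $\sup_{0<\tau\le t}\|u(\tau)\|_\infty=\rho^{-\beta}$. Suppose that $\rho^{2s}\le\e(1-t)$. We derive a contradiction
if $\e=\e(N,s,p,M)$ is small, and this proves the theorem.

For small $\e$ we have $\rho^{-\beta}>4M$ and $\rho^{2s}\le t_*/2$. So there is $t_0\in(3t_*,t]$ with $\|u(t_0)\|_\infty>\rho^{-\beta}/2$, and
$t_1:=t_0-\rho^{2s}\ge\frac52t_*$. Since $|u|^{p-1}\le\rho^{-2s}$ up to the time $t$, iteration of Duhamel's formula gives
$|u(t_0)|\le e\,P_{\rho^{2s}}*|u(t_1)|$. By \eqref{hk} and the Cauchy--Schwarz inequality, we can choose $x_0$ such that
\[
W(t_1)\ge c,\qquad\text{where }W(\tau):=\rho^{\beta-N/2}\|\psi_\rho u(\tau)\| .
\]
Let $r=\Lambda\rho$ and $r'=\Lambda'\rho$ belong to $\{r_j\}$, with $1\le\Lambda\le\Lambda'$ and $(r')^{2s}\le1-t$. By \eqref{GKest} for $r$ and by \eqref{hol}, there is
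$\tau\in(t_1-r^{2s},t_1)$ with
\[
W(\tau)^{p+1}\le C\rho^\delta\int\psi_r^2|u(\tau)|^{p+1}dx\le C\Lambda^{-\delta}.
\]
By \eqref{GKest} for $r'$,
\[
|W(t_1)-W(\tau)|^2\le\rho^{2\beta-N}r^{2s}\int_\tau^{t_1}\!\!\int\psi_{r'}^2u_t^2\le C\Lambda^{2s}(\Lambda')^{-\delta}.
\]
Hence $c\le C\Lambda^{-\delta/(p+1)}+C\Lambda^s(\Lambda')^{-\delta/2}$. Cho$\!$ose $\Lambda_1\ge1$, and then $\Lambda_2\ge\Lambda_1/\theta$, so large that this fails for all
$\Lambda\in[\Lambda_1,\Lambda_1/\theta]$ and $\Lambda'\in[\Lambda_2,\Lambda_2/\theta]$. If $\e\le(\theta r_0/\Lambda_2)^{2s}$, there are admissible radii $r,r'$ with
$\Lambda,\Lambda'$ in these intervals. This is the desired contradiction.
\end{proof}

\section{The Sobolev critical and supercritical case}\label{S4}

Here we prove Theorem \ref{T1}(ii). In view of part (i), we may assume $s=1$, $N\ge3$ and $\ell>0$.
Since $p\ge p_S(N,0)$ is allowed, Proposition \ref{P0} is no longer available, and we work with integral estimates only.

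Let $0\le w\in C_c^2(\RN)$, $\nu\in S^{N-1}$ and $\lambda>0$. For $x\in\RN$ put
\[
d_\nu(x,\lambda):=\sup\{r\ge0\mid w(x+\tau\nu)>\lambda\text{ for all }0<\tau<r\},\qquad l_\nu:=d_\nu+d_{-\nu}.
\]
If $w(x)>\lambda$, the component of $\{w>\lambda\}\cap(x+\R\nu)$ containing $x$ is an interval of length $l_\nu(x,\lambda)$. We denote its
endpoints by $x^\pm$. Polar coordinates centered at $x$ and H\"older's inequality give
\begin{equation}\label{polar}
\int_{S^{N-1}}l_\nu(x,\lambda)\,d\nu\le C\,|\{w>\lambda\}|^{1/N}\qquad\text{for all }x\in\RN .
\end{equation}
We define a positive measure $\cM_\nu$, of total mass $\int w\,dx$, by
\[
\cM_\nu(g):=\int_0^\infty\int_{\{w>\lambda\}}\frac{g(x^+)+g(x^-)}2\,dx\,d\lambda,\qquad g\in C(\RN).
\]

\begin{lemma}\label{Lst}
For every $g\in C(\RN)$,
\begin{equation}\label{M1}
|\cM_\nu(g)|\le\int_{\{w>0\}}|g|\,|\nabla w|\,l_\nu(x,w(x))\,dx .
\end{equation}
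Furthermore,
\begin{equation}\label{M2}
\cM_\nu(-\Delta w)\le\int_{\RN}\Bigl(\frac12|\nabla w|^2-(\partial_\nu w)^2\Bigr)dx .
\end{equation}
\end{lemma}

\begin{proof}
Let $\nu=e_1$. On each line parallel to $e_1$, a component $I$ of $\{w>\lambda\}$ contributes $\frac12|I|(g(x^+)+g(x^-))$, and $w(x^\pm)=\lambda$.
The sum over $I$ is at most $\sum_{w(x)=\lambda}|g(x)|\,l_\nu(x,\lambda)$ in absolute value. Integration in $\lambda$ and the one-dimensional area formula give \eqref{M1}.

Let $c_I$ be the first coordinate of the midpoint of $I$. For $g\in C^1$,
\[
\tfrac12|I|\bigl(g(x^+)+g(x^-)\bigr)=\int_I\bigl(g+(x_1-c_I)\partial_1g\bigr)\,dx_1 .
\]
We take $g=w_\e:=P_\e*w$, where $P_\e$ is the Gaussian heat kernel. Let $\Sigma:=\{(x,\lambda)\mid0<\lambda<w(x)\}$. For
$(x,\lambda),(y,\lambda')\in\Sigma$ let $I,J$ be the corresponding intervals. Since $\partial_1P_\e$ is odd,
\begin{align*}
\cM_\nu(w_\e)-\int ww_\e\,dx&=\iint_{\Sigma\times\Sigma}(x_1-c_I)\,\partial_1P_\e(x-y)\\
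&=\frac12\iint_{\Sigma\times\Sigma}\bigl((x_1-y_1)-(c_I-c_J)\bigr)\,\partial_1P_\e(x-y).
\end{align*}
Fix $I$ and $J$. The integral $\int_I\int_J\partial_1P_\e(x-y)\,dy_1\,dx_1$ is the derivative, at $c_I-c_J$, of the convolution of a
centered Gaussian with the indicator functions of two centered intervals. This convolution is even and nonincreasing on $(0,\infty)$. Hence
$(c_I-c_J)\int_I\int_J\partial_1P_\e(x-y)\le0$. With the unitary Fourier transform, we obtain
\begin{align*}
\cM_\nu(w_\e)&\ge\int ww_\e\,dx+\frac12\iint w(x)w(y)(x_1-y_1)\,\partial_1P_\e(x-y)\,dx\,dy\\
&=\int\Bigl(\frac12+\e\xi_1^2\Bigr)e^{-\e|\xi|^2}|\widehat w|^2\,d\xi .
\end{align*}
On the other hand $\cM_\nu(w)=\int_0^\infty\lambda\,|\{w>\lambda\}|\,d\lambda=\frac12\|w\|^2$, and $(w-w_\e)/\e\to-\Delta w$ uniformly as $\e\to0$.
Subtracting, dividing by $\e$ and letting $\e\to0$, we get \eqref{M2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}{\rm(ii)}]
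By parabolic regularity, $u$ and $u_t$ are of class $C^{2,1}$. Put
\[
F:=|x|^\ell u^{p+1},\qquad H:=\frac12|\nabla u|^2-\frac F{p+1},\qquad \Theta:=\nabla u\otimes\nabla u-H\,\mathrm{Id}.
\]
The equation gives $H_t=\diver(u_t\nabla u)-u_t^2$ and $u_t\nabla u=\diver\Theta-\frac\ell{p+1}\frac x{|x|^2}F$. Hence, for $\phi\in C_c^2(\R^{N+1})$,
\begin{align}
\iint\phi u_t^2&=\iint\bigl(\phi_tH-u_t\nabla\phi\cdot\nabla u\bigr)
=\iint\Bigl(\phi_tH+D^2\phi:\Theta+\frac\ell{p+1}\frac{x\cdot\nabla\phi}{|x|^2}F\Bigr).\label{id1}
\end{align}
Multiplication of the equation by $\phi u$ gives
\begin{equation}\label{id2}
\iint\phi\bigl(|\nabla u|^2-F\bigr)=\frac12\iint u^2(\phi_t+\Delta\phi).
\end{equation}
Let $\cE(R):=R^{\delta-2}\iint_{Q_R}(|\nabla u|^2+F)$. The first equality in \eqref{id1}, with $\phi$ the square of a cut-off function, yields
\begin{equation}\label{dis}
\iint_{Q_{R/2}}u_t^2\le CR^{-\delta}\cE(R).
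\end{equation}
If $\cE$ is bounded along a sequence $R\to\infty$, then $u_t\equiv0$. In that case $\int_{B_R}F\,dx\le R^{-\delta}\cE(R)\to0$ along the sequence, so $u\equiv0$.
It remains to derive a contradiction from the assumption that $\cE(R)\to\infty$ as $R\to\infty$.

\medskip\noindent\textbf{Step 1:} \textsl{The limit measures.}

\smallskip
Let $\eta(t)$ be smooth and nonincreasing, with $\eta=1$ for $t\le1$ and $\eta=0$ for $t\ge2$. Following the localized test functions of
Brakke \cite{Bra}, we set
\[
\phi_0:=\eta\,\varpi_+^3,\qquad\varpi(x,t):=\delta(t+1)+2-|x|^2 .
\]
Then $\phi_0\in C_c^2(\R^{N+1})$, and $\varpi\ge1$ on $\overline{Q_1}$. Fix $\Lambda>2$ with $\supp\phi_0\subset Q:=Q_{\Lambda/2}$.

By \eqref{id2} and the growth assumption, $\cE$ grows at most polynomially. So there are $R_k\to\infty$ with $\cE(\Lambda R_k)\le C\cE(R_k)$.
Write $\cE_k:=\cE(R_k)$, $u_k:=u^{0,R_k}$ and $F_k:=|x|^\ell u_k^{p+1}$. By scaling and \eqref{dis},
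\begin{equation}\label{bds}
\iint_{Q_1}\bigl(|\nabla u_k|^2+F_k\bigr)=\cE_k\to\infty,\qquad
\iint_Q\bigl(|\nabla u_k|^2+F_k+|\partial_tu_k|^2\bigr)\le C\cE_k .
\end{equation}
For small $\e>0$, Poincar\'e's inequality gives
$\int_{B_\e}u_k^2\le C\e^2\int_{B_{2\e}}|\nabla u_k|^2+C\int_{B_{2\e}\setminus B_\e}u_k^2$. Using H\"older's inequality on $\{|x|\ge\e\}$, we find
$\iint_Qu_k^2\le C\e^2\cE_k+C_\e\cE_k^{2/(p+1)}$. Thus
\begin{equation}\label{L2}
\iint_Qu_k^2=o(\cE_k).
\end{equation}
Along a subsequence, $\cE_k^{-1}F_k\rightharpoonup\mu$ and $\cE_k^{-1}\nabla u_k\otimes\nabla u_k\rightharpoonup A$ as Radon measures in $Q$, with $A$ matrix-valued.
By \eqref{id2} and \eqref{L2} we have $\tr A=\mu$. Then \eqref{bds} gives
\begin{equation}\label{mass}
\mu(\overline{Q_1})\ge\tfrac12 .
\end{equation}
Put $\gamma:=\frac12-\frac1{p+1}$. The quantities $H$ and $\Theta$ of $u_k$, divided by $\cE_k$, converge to $\gamma\mu$ and to $\Theta_\infty:=A-\gamma\mu\,\mathrm{Id}$.

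\medskip\noindent\textbf{Step 2:} \textsl{$\Theta_\infty$ is negative semidefinite on $Q\setminus\{x=0\}$.}

\smallskip
Let $0\le\chi\in C_c^\infty(Q\setminus\{x=0\})$ and $w:=\chi u_k$. Constants may depend on $\chi$, but not on $k$. Take
$\zeta\in C_c^\infty(\RN\setminus\{0\})$ with $0\le\zeta\le1$ and $\zeta=1$ on the projection of $\supp\chi$, and an integer $n\ge2p/(p-1)$.
The function $y(t):=\int\zeta^nu_k\,dx$ satisfies
\[
y'\ge c\int\zeta^nu_k^p\,dx-C\int\zeta^{n-2}u_k\,dx\ge cy^p-C .
\]
Since $y$ is finite for all times, $y\le C$. As $w$ has bounded support, it follows that
\begin{equation}\label{lev}
|\{w(\cdot,t)>\lambda\}|\le C(1+\lambda)^{-1}\qquad\text{for all }t\in\R,\ \lambda>0 .
\end{equation}
For $\sigma>0$ let $b:=|x|^\ell(\chi+\sigma)^{1-p}$. Then
\[
-\Delta w=\chi|x|^\ell u_k^p-g\ge bw^p-g,\qquad g:=\chi\partial_tu_k+2\nabla\chi\cdot\nabla u_k+u_k\Delta\chi,
\]
and $\iint_{\supp\chi}(g^2+u_k^{p+1})\le C\cE_k$ by \eqref{bds} and \eqref{L2}. At each fixed time, we have $w(x^\pm)=\lambda$ and
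$|b(x^\pm)-b(x)|\le C_\sigma l_\nu(x,\lambda)$ when $w(x)>\lambda$. Therefore
\[
\cM_\nu(bw^p)\ge\frac1{p+1}\int bw^{p+1}dx-C_\sigma\int_0^\infty\lambda^p\int_{\{w>\lambda\}}l_\nu(x,\lambda)\,dx\,d\lambda .
\]
We combine this with Lemma \ref{Lst} and integrate in time. The result is
\begin{equation}\label{key}
\iint\Bigl((\partial_\nu w)^2-\frac12|\nabla w|^2+\frac{bw^{p+1}}{p+1}\Bigr)\le\mathcal R_k(\nu),
\end{equation}
where
\[
\mathcal R_k(\nu):=\iint_{\{w>0\}}\Bigl(C_\sigma\int_0^{w}\lambda^pl_\nu(x,\lambda)\,d\lambda+|g|\,|\nabla w|\,l_\nu(x,w)\Bigr)dx\,dt\ge0 .
\]
By \eqref{polar} and \eqref{lev},
\[
\int_{S^{N-1}}\mathcal R_k(\nu)\,d\nu\le C_\sigma\iint w^{p+1-\frac1N}+C\cE_k^{1/2}\Bigl(\iint|\nabla w|^2(1+w)^{-\frac2N}\Bigr)^{1/2}.
\]
The first term is $o(\cE_k)$ by H\"older's inequality. So is the second, because integration by parts and H\"older's inequality give
\[
\iint|\nabla w|^2(1+w)^{-\frac2N}=\frac N{N-2}\iint(-\Delta w)\bigl((1+w)^{1-\frac2N}-1\bigr)
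\le C\iint\bigl(u_k^p+|g|\bigr)w^{1-\frac2N}=o(\cE_k).
\]
Hence $\mathcal R_k(\nu)/\cE_k\to0$ for a.e.\ $\nu$, along a subsequence. We divide \eqref{key} by $\cE_k$ and use \eqref{L2} to obtain
\[
\int\chi^2\,d\Bigl(\nu\cdot A\nu-\frac\mu2\Bigr)+\frac1{p+1}\int\chi^{p+1}(\chi+\sigma)^{1-p}\,d\mu\le0 .
\]
This holds for a.e.\ $\nu$, and then for all $\nu$ by continuity. Letting $\sigma\to0$, we get $\int\chi^2\,d(\nu\cdot\Theta_\infty\nu)\le0$. Since
$\chi$ and $\nu$ are arbitrary, Step 2 is proved.

\medskip\noindent\textbf{Step 3:} \textsl{Conclusion.}

\smallskip
We use \eqref{id1} for $u_k$ with $\phi=\phi_0$, divide by $\cE_k$ and let $k\to\infty$. The left-hand side is nonnegative, and
\[
\partial_t\phi_0\le3\delta\eta\varpi_+^2,\qquad\nabla\phi_0=-6\eta\varpi_+^2\,x,\qquad
D^2\phi_0=-6\eta\varpi_+^2\,\mathrm{Id}+24\eta\varpi_+\,x\otimes x .
\]
By Step 2 the measure $(x\otimes x):\Theta_\infty$ is nonpositive. Moreover $\tr\Theta_\infty=(1-N\gamma)\mu$ and
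$1-N\gamma+\frac\ell{p+1}=\gamma\delta$. Hence
\[
0\le(3\gamma\delta-6\gamma\delta)\int\eta\varpi_+^2\,d\mu\le-3\gamma\delta\,\mu(\overline{Q_1}).
\]
Since $\gamma\delta>0$, this contradicts \eqref{mass}.
\end{proof}

\begin{remark}\label{R4}
The identity \eqref{id1} uses that the energy flux $u_t\nabla u$ is also the term produced by the divergence of the stress tensor $\Theta$.
These two quantities differ when $s<1$, and this is why Theorem \ref{T1}(ii) is restricted to $s=1$.
\end{remark}

\end{document}
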